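\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rk}{Remark}

\newcommand{\arb}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\avg}{avg}

\title{The arboreal gas has a continuous phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewenvironment{abstract}
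 {\small\par\noindent\textbf{\abstractname.}\ }
 {\par\medskip}

\begin{document}
\maketitle

\begin{abstract}
We prove that the percolation probability of the arboreal gas on $\Z^d$ is a continuous function of the parameter $\beta$ in every dimension $d\geq 3$. In particular, there is no infinite tree at the critical point. We also prove that the finite trees are critical-like at every parameter at which the model percolates: the probability that $x$ and $y$ lie in the same finite tree is asymptotic to a constant multiple of $|x-y|^{2-d}$. This was previously known only for large $\beta$. Our method, which is based on log-concavity, also gives a short proof that the wired arboreal gas percolates for large $\beta$ on every transient transitive graph.
\end{abstract}

\section{Introduction}
Give each edge $e$ of a finite graph a weight $W_e\geq 0$. The \emph{arboreal gas} $\arb$ is the law of a random spanning forest $\omega$ chosen with probability proportional to $\prod_{e\in\omega}W_e$. When every weight equals $\beta$, this is bond percolation of parameter $\beta/(1+\beta)$ conditioned to contain no cycle. The usual correlation inequalities and monotone couplings of percolation theory are not available after this conditioning. Even the conjectured negative correlation of two edges \cite{GW} remains open; see \cite{CR} for recent progress.

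The phase transition of the model is understood in two exactly solvable settings: the complete graph \cite{LP,MY}, and the wired regular tree, which was treated by Easo \cite{Easo} and by Ray and Xiao \cite{RX}. In both, the transition is continuous, and the finite trees look critical throughout the supercritical phase. Much less is known on $\Z^d$. Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} proved that the model never percolates when $d=2$. For $d\geq3$ and $\beta$ sufficiently large, Bauerschmidt, Crawford and Helmuth \cite{BCH} used a renormalisation group analysis to prove that it percolates and that the two-point function of its finite trees decays like $|x|^{2-d}$. Halberstam and Hutchcroft \cite{HH} proved that the infinite trees are one-ended, and that there is at most one when $d\leq4$. Simulations \cite{DGS} indicate that the transition is continuous. However, the method of \cite{BCH} is perturbative, so it gives no information near the critical point.

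Our aim is to show that both features of the solvable examples hold on $\Z^d$ for every $d\geq3$. As in \cite{BCH}, we reach infinite volume through a vanishing external field. Let $\arb^N_{\beta,h}$ be the arboreal gas on the torus $(\Z/N\Z)^d$ with edge weights $\beta$, together with an extra vertex $\partial$ that is joined to every other vertex by an edge of weight $h$. Call a sequence $(N_k,h_k)$ \emph{admissible} if $h_k\to0$ and $h_kN_k\to\infty$. An \emph{infinite-volume arboreal gas} $\arb_\beta$ is any weak limit of the law of the lattice edges under $\arb^{N_k}_{\beta,h_k}$ along an admissible sequence. This includes the limits of \cite{BCH}, in which $N\to\infty$ and then $h\to0$. More generally, following \cite{HH}, a \emph{Gibbs measure} is any weak limit of arboreal gases of parameter $\beta$ on finite subgraphs exhausting $\Z^d$, with the boundary vertices merged according to arbitrary, possibly random, partitions. We write $o$ for the origin, $|x|$ for the Euclidean norm, $K_x$ for the tree of open lattice edges containing $x$, and $|K_x|$ for its number of vertices. Finally, $R_d$ is the effective resistance from $o$ to infinity in $\Z^d$.

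\begin{thm}\label{thm:main}
Let $d\geq3$. There is a function $\theta:(0,\infty)\to[0,1]$ with the following properties.
\begin{enumerate}[topsep=0pt]
\item Every infinite-volume arboreal gas satisfies $\arb_\beta(|K_o|=\infty)=\theta(\beta)$, and every translation-invariant Gibbs measure $\mu$ satisfies $\mu(|K_o|=\infty)\leq\theta(\beta)$. We have $\theta(\beta)=0$ for small $\beta$, and $\theta(\beta)\geq1-5R_d/\beta$ for $\beta>10^4R_d$.
\item The function $\theta$ is continuous. In particular, at $\beta_c:=\inf\{\beta:\theta(\beta)>0\}$, all trees are almost surely finite under every translation-invariant Gibbs measure.
\item If $\theta(\beta)>0$, then for every infinite-volume arboreal gas $\arb_\beta$ there is a constant $\alpha\in(0,\infty)$ such that
\[
\arb_\beta\big(x\in K_o,\ |K_o|<\infty\big)\sim\frac{\alpha}{|x|^{d-2}}\qquad\text{as }|x|\to\infty .
\]
\end{enumerate}
\end{thm}

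On the wired regular tree, the finite supercritical trees are distributed as critical percolation clusters \cite{Easo,RX}, so their volumes have tails of order $n^{-1/2}$. The next corollary says that on $\Z^d$ the tails are, on average, at least as heavy.

\begin{cor}[Heavy tails]\label{cor:volume}
Let $d\geq 3$ and $\theta(\beta)>0$. For every infinite-volume arboreal gas $\arb_\beta$ there is $c>0$ such that for all $n\geq1$,
\[
\frac1n\sum_{k=1}^n\arb_\beta\big(k\leq|K_o|<\infty\big)\geq
\begin{cases}cn^{-1/3}&\text{if }d=3,\\ cn^{-1/2}&\text{if }d\geq4.\end{cases}
\]
\end{cor}

Our proof that the model percolates for large $\beta$ uses no symmetry, and it gives the following criterion on arbitrary graphs.

\begin{thm}\label{thm:resistance}
Consider a finite connected weighted graph with a distinguished vertex $\partial$. Let $R(x)$ be the effective resistance from $x$ to $\partial$ when the weights are viewed as conductances.
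\begin{enumerate}[topsep=0pt]
\item For every vertex $x$, we have $\arb(x\ncon\partial)\geq R(x)\,\arb(x\con\partial)^2$.
\item If $\max_yR(y)\leq10^{-4}$, then $\arb(x\ncon\partial)\leq5R(x)$ for every vertex $x$.
\end{enumerate}
\end{thm}

For example, take an exhaustion of an infinite, connected, locally finite transitive graph, and wire the boundary of the $n$th set to a vertex $\partial_n$. If the graph is recurrent, then $\arb(x\con\partial_n)\to0$ for every $\beta$. If it is transient, with resistance $R$ to infinity, then for $\beta\geq10^4R$ each vertex lies in an infinite tree with probability at least $1-5R/\beta$ under every subsequential limit.

To prove these results, we write the connection probability $\arb(x\con\partial)$ as the mean of a positive random variable $\psi_x$. The key observation is that $\log\psi_x$ is a convex function of a log-concave random vector. As a result, one estimate on the probability that $\psi_x$ is moderately small implies a bound on its negative moments. Conversely, negative moments control the fluctuations of $\psi$ through Thomson's principle. These two implications form a bootstrap. Starting it from $\beta=\infty$ gives Theorem~\ref{thm:resistance}, and starting it from an arbitrary point with $\theta(\beta)>0$ gives the continuity of $\theta$.

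\begin{rk}
We do not prove that $\theta$ is monotone. Our results apply at every point of the open set $\{\theta>0\}$ and show that $\theta$ vanishes on its boundary, but they do not show that this set is an interval. Nor do we prove upper bounds matching Corollary~\ref{cor:volume}.
\end{rk}

\begin{rk}
The representation itself is not new. The field $\log\psi$ is the horospherical field of \cite{BCHS}, where Ward identities for it and a Mermin--Wagner theorem related to item 1 of Theorem~\ref{thm:resistance} were proved. We use it in the random Schr\"odinger coordinates that Sabot, Tarr\`es and Zeng \cite{STZ,SZ} introduced for the vertex-reinforced jump process, and we rederive what we need. Convexity and random conductances have been used for other hyperbolic sigma models in \cite{SpZ} and \cite{DSZ}, respectively, and Gerard \cite{Gerard} applied the homogenisation results of \cite{ADS} to the weakly reinforced jump process. The only earlier theorem about the arboreal gas that we rely on is the one-endedness theorem of \cite{HH}.
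\end{rk}

\section{A log-concave representation}\label{sec:rep}
In this section, we construct the field $\psi$ and establish the properties that drive the rest of the paper. Let $V$ be a finite set, and give each pair of distinct points of $V\cup\{\partial\}$ a weight $W_{xy}\geq0$. We write $h_x:=W_{x\partial}$, we write $|W|$ for the sum of all the weights, and we write $Z(W)$ for the total weight of the spanning forests. Whenever we merge vertices, we discard loops and add the weights of parallel edges. Then
\begin{equation}\label{eq:del-con}
Z(W)=Z(W\backslash ij)+W_{ij}\,Z(W/ij)\qquad\text{and}\qquad\frac{\partial\log Z}{\partial W_{ij}}=\arb(i\ncon j),
\end{equation}
where $W\backslash ij$ is obtained by setting $W_{ij}$ to zero and $W/ij$ by merging $i$ with $j$.

Given $b\in\R^V$, let $H=H(b)$ be the $V\times V$ matrix with diagonal entries $b_x$ and off-diagonal entries $-W_{xy}$. We write $H>0$ if $H$ is positive definite, and in this case we set $\Gamma:=H^{-1}$. By the Perron--Frobenius theorem, the Neumann series for $\Gamma$ then converges, so
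\begin{equation}\label{eq:walks}
\Gamma_{xy}=\sum_{n\geq0}\ \sum_{x=x_0,x_1,\dots,x_n=y}\frac{W_{x_0x_1}\cdots W_{x_{n-1}x_n}}{b_{x_0}\cdots b_{x_n}}\geq0,
\end{equation}
where the inner sum is over walks in $V$. We will use Pr\'ekopa's theorem \cite{Prekopa} that the marginals of a log-concave function are log-concave. The last assertion of the next lemma also follows from \cite{ALOV,BH}.

\begin{lem}\label{lem:partition}
We have
\begin{equation}\label{eq:partition}
e^{-|W|}Z(W)=\int_{H>0}\sqrt{\det H}\,\exp\Big(-\tfrac12\tr H-\tfrac12\ip{h}{\Gamma h}\Big)\frac{db}{(2\pi)^{|V|/2}}.
\end{equation}
The integrand, extended by zero, is jointly log-concave in $(b,W)$. In particular, $\log Z$ is concave in $W$.
\end{lem}

\begin{proof}
For weights $W$ on a finite set $S$, let
\[
I(W):=\int_{\bar H>0}\sqrt{\det\bar H}\,e^{-\frac12\tr\bar H}\frac{db}{(2\pi)^{|S|/2}},
\]
where $\bar H$ is the $S\times S$ matrix with diagonal $b\in\R^S$ and off-diagonal entries $-W_{xy}$. When $S=V\cup\{\partial\}$, we have $\det\bar H=p\det H$ with $p:=b_\partial-\ip{h}{\Gamma h}$. Since $\int_0^\infty\sqrt p\,e^{-p/2}dp=\sqrt{2\pi}$, the right-hand side of \eqref{eq:partition} equals $I(W)$.

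Now let $S=V\cup\{i,j\}$, and let $a,a'\in\R^V$ be the weights at $i$ and $j$. The Schur complement of $H$ in $\bar H$ has diagonal entries $p:=b_i-\ip{a}{\Gamma a}$ and $q:=b_j-\ip{a'}{\Gamma a'}$, and off-diagonal entry $-w$, where $w:=W_{ij}+\ip{a}{\Gamma a'}\geq0$. Substituting $p=r+s$ and $q=r-s$,
\[
\iint_{p>0,\ pq>w^2}\sqrt{pq-w^2}\,e^{-(p+q)/2}\,dp\,dq=\pi\int_w^\infty(r^2-w^2)e^{-r}\,dr=2\pi(1+w)e^{-w}.
\]
Therefore
\[
I(W)=e^{-W_{ij}}\int_{H>0}\big(1+W_{ij}+\ip{a}{\Gamma a'}\big)\sqrt{\det H}\,\exp\Big(-\tfrac12\tr H-\tfrac12\ip{a+a'}{\Gamma(a+a')}\Big)\frac{db}{(2\pi)^{|V|/2}}.
\]
By the previous paragraph, this says that $e^{|W|}I(W)$ satisfies the recursion in \eqref{eq:del-con}. It equals $1$ when $W=0$, so it equals $Z(W)$ by induction on the number of positive weights.

For log-concavity, note that $H$ is linear in $(b,W)$, that $\log\det$ is concave on the convex cone $\{H>0\}$, and that $\ip{h}{\Gamma h}=\sup_f\big(2\ip hf-\ip f{Hf}\big)$ is convex in $(H,h)$. Concavity of $\log Z$ follows from Pr\'ekopa's theorem.
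\end{proof}

For the rest of this section, assume that $h_x>0$ for every $x$. Let $\nu$ be the probability measure on $b$ whose density is proportional to the integrand in \eqref{eq:partition}. The symbols $\E$, $\Var$, $\Cov$ and $\|\cdot\|_p$ refer to $\nu$. Define
\[
\psi:=\Gamma h\in(0,\infty)^V\qquad\text{and}\qquad\psi_\partial:=1 .
\]
Given a tree $A$ with vertices in $V$, possibly a single vertex, we write $W_A$ for the product of its edge weights and $\Gamma_A$ for the principal submatrix of $\Gamma$ indexed by its vertices.

\begin{lem}\label{lem:dictionary}
Let $x,y\in V$.
\begin{enumerate}[topsep=0pt]
\item For every tree $A$ with vertices in $V$, we have $W_A\,\E\det\Gamma_A=\arb(A\subseteq\omega,\ A\ncon\partial)$.
\item We have $\E\Gamma_{xy}=\arb(x\con y,\ x\ncon\partial)$ and $\E\psi_x=\arb(x\con\partial)$.
\item We have $\nu(\psi_x\leq1)\geq\frac12$, and $\E\psi_x^s=\E\psi_x^{3-s}$ for every $s\in\R$. In particular, $\E\psi_x^2=\E\psi_x$ and $\E\psi_x^3=1$.
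\end{enumerate}
\end{lem}

\begin{proof}
Let $H'$ and $h'$ be the restrictions of $H$ and $h$ to $V\backslash\{x\}$, let $\Gamma':=(H')^{-1}$, and let $a:=(W_{xz})_{z\in V\backslash\{x\}}$. Put $p:=b_x-\ip a{\Gamma'a}$ and $w:=h_x+\ip a{\Gamma'h'}>0$. Block inversion gives
\[
\det H=p\det H',\qquad\Gamma_{xx}=\frac1p,\qquad\psi_x=\frac wp,\qquad\ip h{\Gamma h}=\ip{h'}{\Gamma'h'}+\frac{w^2}p .
\]
So given $H'$, the density of $p$ is proportional to $\sqrt p\,e^{-p/2-w^2/(2p)}$. Equivalently, the density of $t:=\log\psi_x$ is proportional to $e^{-3t/2-w\cosh t}$. Item 3 follows by comparing $t$ with $-t$.

Next, recall that $\int_0^\infty p^{-1/2}e^{-p/2-w^2/(2p)}dp=\sqrt{2\pi}\,e^{-w}$. So if we multiply the density of $\nu$ by $\Gamma_{xx}$ and integrate out $b_x$, we obtain
\[
\frac{e^{|W|-h_x}}{Z(W)\,(2\pi)^{(|V|-1)/2}}\sqrt{\det H'}\,\exp\Big(-\tfrac12\tr H'-\tfrac12\ip{h'+a}{\Gamma'(h'+a)}\Big).
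\]
By Lemma~\ref{lem:partition}, this is $Z(W/x\partial)/Z(W)$ times the density of the measure $\nu$ associated with $W/x\partial$. If $x$ is a vertex of $A$, then $\det\Gamma_A$ is $\Gamma_{xx}$ times the principal minor of $\Gamma'$ on the other vertices of $A$. By induction over vertex sets, $\E\det\Gamma_A=Z(W^*)/Z(W)$, where $W^*$ is obtained by merging all the vertices of $A$ with $\partial$. The forests that contain $A$ and do not connect it to $\partial$ have total weight $W_AZ(W^*)$. This proves item 1.

Expanding the cofactor in Cramer's rule gives
\begin{equation}\label{eq:paths}
\Gamma_{xy}=\sum_\gamma W_\gamma\frac{\det H_{V\backslash\gamma}}{\det H}=\sum_\gamma W_\gamma\det\Gamma_\gamma,
\end{equation}
where $\gamma$ ranges over the self-avoiding paths from $x$ to $y$ in $V$. So item 1 implies the formula for $\E\Gamma_{xy}$. Finally, deleting the last edge of the path from $x$ to $\partial$ shows that $\arb(x\con\partial)=\sum_yh_y\,\arb(x\con y,\ x\ncon\partial)=\E\psi_x$.
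\end{proof}

The next lemma is the observation described in the introduction.

\begin{lem}\label{lem:tail}
Let $X$ be a deterministic convex combination of $(\psi_x)_{x\in V}$, let $k\geq1$ be an integer, and let $0<r\leq s/2$. If
\[
\nu(X\leq s)\geq\tfrac12\qquad\text{and}\qquad\nu(X\leq r)\leq\tfrac12(r/s)^{k+1},
\]
then $\E X^{-k}\leq\frac98r^{-k}$.
\end{lem}

\begin{proof}
Each term of \eqref{eq:walks} is log-convex in $b$, and sums of log-convex functions are log-convex. So the set $\{(b,u):H>0,\ \log X\leq u\}$ is convex. By Lemma~\ref{lem:partition} and Pr\'ekopa's theorem, $u\mapsto\nu(X\leq e^u)$ is log-concave. Given $t\in(0,r]$, write $r=t^\lambda s^{1-\lambda}$ with $\lambda\in(0,1]$. Then
\[
\big(2\nu(X\leq t)\big)^\lambda\leq\big(2\nu(X\leq t)\big)^\lambda\big(2\nu(X\leq s)\big)^{1-\lambda}\leq2\nu(X\leq r)\leq(t/s)^{\lambda(k+1)}.
\]
Thus $\nu(X\leq t)\leq\frac12(t/s)^{k+1}$ for every $t\leq r$, and
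\[
\E X^{-k}=\int_0^\infty kt^{-k-1}\nu(X\leq t)\,dt\leq r^{-k}+\frac{kr}{2s^{k+1}}\leq r^{-k}\big(1+k2^{-k-2}\big)\leq\tfrac98r^{-k}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:variance}
If $F$ is continuously differentiable and $\E F(\psi)^2<\infty$, then $\Var F(\psi)\leq\E\ip{\nabla F(\psi)}{\Gamma\,\nabla F(\psi)}$.
\end{lem}

\begin{proof}
Write the density of $\nu$ on its open convex support as $e^{-\Phi}$, and let $\Psi$ be the diagonal matrix with entries $\psi_x$. Since $\partial\psi_x/\partial b_y=-\Gamma_{xy}\psi_y$, the Hessian of $\Phi$ has entries $\psi_x\Gamma_{xy}\psi_y+\frac12\Gamma_{xy}^2$. By the Schur product theorem, $\operatorname{Hess}\Phi\geq\Psi\Gamma\Psi>0$. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that $\Var F\leq\E\ip{\nabla_bF}{(\operatorname{Hess}\Phi)^{-1}\nabla_bF}$. Now substitute $\nabla_bF=-\Psi\Gamma\,\nabla F(\psi)$.
\end{proof}

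Finally, we interpret $\Gamma$ electrically. Define random conductances $c_{xy}:=W_{xy}\psi_x\psi_y$ on $V\cup\{\partial\}$. Since $H\psi=h$, the matrix $\Psi H\Psi$ is the Laplacian of this network grounded at $\partial$. Its inverse is the Green function
\[
g(x,y):=\frac{\Gamma_{xy}}{\psi_x\psi_y}.
\]
Let $v\in\R^V$. For every function $f$ with $f(\partial)=0$, and every flow $j$ with divergence $v_x$ at each $x\in V$, the Dirichlet and Thomson principles give
\begin{equation}\label{eq:thomson}
2\ip vf-\sum_{e=xy}c_e\big(f(x)-f(y)\big)^2\ \leq\ \ip v{gv}\ \leq\ \sum_e\frac{j(e)^2}{c_e}.
\end{equation}

\section{Percolation via effective resistances}
In this section, we run the bootstrap in its simplest form.

\begin{proof}[Proof of Theorem~\ref{thm:resistance}]
Adding $\eps$ to every $h_x$ can only decrease the resistances, and all the quantities in the statement are continuous as $\eps\to0$. So we may assume that $h_x>0$ for every $x$. By Lemma~\ref{lem:dictionary},
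\begin{equation}\label{eq:two-ways}
\arb(x\ncon\partial)=\E\big[\psi_x^2\,g(x,x)\big]=\E(1-\psi_x)^2 .
\end{equation}
The same lemma gives $\E\psi_y^2\leq1$ for every $y$, so $\E c_e\leq W_e$. Apply the first inequality in \eqref{eq:thomson} with $v=\psi_x\mathbf 1_x$ and a deterministic $f$, and take expectations:
\[
\arb(x\ncon\partial)\geq2\,\arb(x\con\partial)f(x)-\sum_{e=yz}W_e\big(f(y)-f(z)\big)^2 .
\]
The maximum of the right-hand side over $f$ is $R(x)\,\arb(x\con\partial)^2$. This proves item 1.

For item 2, we first claim that for any weights,
\begin{equation}\label{eq:bootstrap}
\max_y\arb(y\ncon\partial)\leq2^{-10}\qquad\Longrightarrow\qquad\arb(x\ncon\partial)\leq5R(x)\quad\text{for every }x.
\end{equation}
Indeed, by \eqref{eq:two-ways} and Markov's inequality, the hypothesis gives $\nu(\psi_y\leq\frac12)\leq2^{-8}$ for every $y$. Lemma~\ref{lem:tail} with $k=6$, $r=\frac12$ and $s=1$ then gives $\E\psi_y^{-6}\leq72$. By H\"older's inequality,
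\[
\E\frac{\psi_x^2}{\psi_y\psi_z}\leq\big(\E\psi_x^3\big)^{2/3}\big(\E\psi_y^{-6}\big)^{1/6}\big(\E\psi_z^{-6}\big)^{1/6}\leq72^{1/3}<5\qquad\text{for all }y,z\in V\cup\{\partial\}.
\]
Let $j$ be the unit current flow from $x$ to $\partial$ for the deterministic conductances $W$. By \eqref{eq:thomson} and \eqref{eq:two-ways},
\[
\arb(x\ncon\partial)\leq\sum_{e=yz}\frac{j(e)^2}{W_e}\,\E\frac{\psi_x^2}{\psi_y\psi_z}\leq5R(x),
\]
which proves \eqref{eq:bootstrap}.

Now suppose that $\max_yR(y)\leq10^{-4}$. For $\lambda\geq1$, let $\delta(\lambda)$ be the value of $\max_y\arb(y\ncon\partial)$ for the weights $\lambda W$. This function is continuous. It tends to $0$ as $\lambda\to\infty$, because the measure then concentrates on spanning trees. Since $5\cdot10^{-4}<2^{-10}$, \eqref{eq:bootstrap} shows that $\delta$ never takes the value $2^{-10}$. So $\delta(1)<2^{-10}$, and item 2 follows from \eqref{eq:bootstrap}.
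\end{proof}

\section{The density of infinite trees}
In this section, we define $\theta$ through the free energy and prove item 1 of Theorem~\ref{thm:main}. From now on, $d\geq3$ is fixed. We write $\Lambda_L:=\{0,\dots,L-1\}^d$ and $m_N(\beta,h):=\arb^N_{\beta,h}(o\con\partial)$.

Let $Z_L(\beta,h)$ be the partition function of the box $\Lambda_L$ with edge weights $\beta$, where each vertex is joined to $\partial$ with weight $h\geq0$. Deleting an edge of weight $w$ changes $\log Z$ by at most $\log(1+w)\leq w$, and $Z$ is multiplicative over subgraphs that meet only at $\partial$. Tiling $\Lambda_{LL'}$ by copies of $\Lambda_L$ and by copies of $\Lambda_{L'}$, we deduce that there is a function $f$ with
\begin{equation}\label{eq:free-energy}
\big|L^{-d}\log Z_L(\beta,h)-f(\beta,h)\big|\leq d\beta/L .
\end{equation}
The function $f$ is continuous, and it is concave in $h$ by Lemma~\ref{lem:partition}. We define
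\begin{equation}\label{eq:theta}
\theta(\beta):=\inf_{\delta>0}\Big(1-\frac{f(\beta,\delta)-f(\beta,0)}\delta\Big)=\lim_{\delta\downarrow0}\Big(1-\frac{f(\beta,\delta)-f(\beta,0)}\delta\Big).
\end{equation}

\begin{lem}\label{lem:theta}
The function $\theta$ is upper semicontinuous, and $m_{N_k}(\beta,h_k)\to\theta(\beta)$ along every admissible sequence.
\end{lem}

\begin{proof}
The first claim holds because $\theta$ is an infimum of continuous functions. For the second, let $f_N(h)$ be $N^{-d}$ times the logarithm of the partition function of $\arb^N_{\beta,h}$. Cutting the torus open shows that $|f_N(h)-f(\beta,h)|\leq2d\beta/N$, and \eqref{eq:del-con} shows that $f_N'(h)=1-m_N(\beta,h)$. By concavity, for $0<h<\delta$,
\[
\theta(\beta)-\frac{4d\beta}{hN}\leq1-\frac{f_N(h)-f_N(0)}h\leq m_N(\beta,h)\leq1-\frac{f_N(\delta)-f_N(h)}{\delta-h}.
\]
Take the limit along the admissible sequence, and then let $\delta\to0$.
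\end{proof}

The next proof is in the spirit of Griffiths' comparison between spontaneous magnetisation and long-range order \cite{Griffiths}. It uses \cite[Theorem 1.4]{HH}: under any translation-invariant Gibbs measure on $\Z^d$, every infinite tree is almost surely one-ended.

\begin{lem}\label{lem:gibbs}
Every translation-invariant Gibbs measure $\mu$ satisfies $\mu(|K_o|=\infty)\leq\theta(\beta)$.
\end{lem}

\begin{proof}
Let $\mu_k\to\mu$ be finite-volume measures as in the definition of a Gibbs measure. Under $\mu_k$, we write $x\con y$ if $x$ and $y$ are connected once the boundary vertices have been merged. Let $D_n(x,y):=\{|K_x|\geq n,\ |K_y|\geq n,\ x\ncon y\}$. We claim that for all $x,y\in\Z^d$,
\begin{equation}\label{eq:unique}
\lim_{n\to\infty}\limsup_{k\to\infty}\mu_k\big(D_n(x,y)\big)=0 .
\end{equation}
Suppose first that $x$ and $y$ are adjacent. Opening $xy$ multiplies the weight by $\beta$ and maps $D_n(x,y)$ injectively into the event that $xy$ is open and separates its tree into two parts with at least $n$ vertices each. This is a cylinder event, and by one-endedness its $\mu$-probability tends to $0$ as $n\to\infty$.

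In general, we induct on the distance from $x$ to $y$. Let $x'$ be a neighbour of $x$ that is closer to $y$, take $k$ large given $n$, and suppose that $D_n(x,y)$ occurs. If $|K_{x'}|\geq n$, then $D_n(x,x')$ or $D_n(x',y)$ occurs. If not, then $K_{x'}$ does not reach the boundary, so $x'$ is connected to neither $x$ nor $y$, and opening $xx'$ produces a configuration in $D_n(x',y)$. Hence $\mu_k(D_n(x,y))\leq\mu_k(D_n(x,x'))+(1+1/\beta)\mu_k(D_n(x',y))$, which proves \eqref{eq:unique}.

Now fix $L\geq3$, and condition on the boundary partition and on all the edges that are not contained in $\Lambda_L$. The conditional law is the arboreal gas on $\Lambda_L$ with some of its boundary vertices merged. Let $v$ be a boundary vertex of $\Lambda_L$ whose tree in the revealed configuration is largest. Join each vertex of $\Lambda_L$ to $v$ by a new edge of weight $\delta\in[0,1]$, and let $\tilde Z(\delta)$ be the partition function of the resulting merged graph. By Lemma~\ref{lem:partition} and \eqref{eq:del-con}, $\log\tilde Z(\delta)-\log\tilde Z(0)$ is at most $\delta$ times the conditional expectation of $|\{x\in\Lambda_L:x\ncon v\}|$. On the other hand, deleting $O(L^{d-1})$ edges turns $\tilde Z(\delta)$ into $Z_{L-2}(\beta,\delta)$. So by \eqref{eq:free-energy}, there is $C=C(d,\beta)$ such that
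\begin{equation}\label{eq:griffiths}
f(\beta,\delta)-f(\beta,0)\leq\frac\delta{L^d}\sum_{x\in\Lambda_L}\mu_k(x\ncon v)+\frac CL .
\end{equation}
If $x\in\Lambda_L$ and $|K_x|\geq nL^d$ with $n\geq2$, then some boundary vertex has a revealed tree with at least $n$ vertices, so $|K_v|\geq n$. Therefore
\[
\mu_k(x\ncon v)\leq\mu_k\big(|K_x|<nL^d\big)+\sum_{y\in\Lambda_L}\mu_k\big(D_n(x,y)\big).
\]
By \eqref{eq:unique}, $\limsup_k\mu_k(x\ncon v)\leq\mu(|K_o|<\infty)$. Letting $k\to\infty$ and then $L\to\infty$ in \eqref{eq:griffiths} gives $f(\beta,\delta)-f(\beta,0)\leq\delta\,\mu(|K_o|<\infty)$. The lemma follows from \eqref{eq:theta}.
\end{proof}

\begin{lem}\label{lem:limit}
Suppose that $\arb_k:=\arb^{N_k}_{\beta,h_k}$ converges to $\arb_\beta$ along an admissible sequence. Then $\arb_\beta(|K_o|=\infty)=\theta(\beta)$. Moreover, if $\mathcal E$ is the event that $K_o$ contains a given finite set of vertices and edges, then
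\[
\arb_k(\mathcal E,\ o\ncon\partial)\to\arb_\beta(\mathcal E,\ |K_o|<\infty).
\]
\end{lem}

\begin{proof}
Choose boxes $B_k\uparrow\Z^d$ with $h_k|B_k|\to0$. With probability at least $1-h_k|B_k|$, no edge from $B_k$ to $\partial$ is open. On this event, given all the edges not contained in $B_k$, the configuration in $B_k$ is an arboreal gas with some boundary vertices merged. So $\arb_\beta$ is a translation-invariant Gibbs measure, and Lemma~\ref{lem:gibbs} applies to it.

Given the lattice edges, $K_o$ is joined to $\partial$ with probability $h_k|K_o|/(1+h_k|K_o|)$. So for every $n$, we have $\arb_k(|K_o|<n,\ o\con\partial)\to0$. Together with Lemma~\ref{lem:theta}, this gives
\[
0\leq\lim_{k\to\infty}\arb_k(|K_o|\geq n,\ o\ncon\partial)=\arb_\beta(|K_o|\geq n)-\theta(\beta).
\]
By Lemma~\ref{lem:gibbs}, the right-hand side must tend to $0$ as $n\to\infty$. This proves the first claim. It also shows that the probability of the symmetric difference of $\{o\ncon\partial\}$ and $\{|K_o|<n\}$ vanishes as $k\to\infty$ and then $n\to\infty$. Since $\mathcal E\cap\{|K_o|<n\}$ is a cylinder event, the second claim follows.
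\end{proof}

In this setting, we write $\tau(x):=\arb_\beta(x\in K_o,\ |K_o|<\infty)$. By Lemmas~\ref{lem:dictionary} and~\ref{lem:limit} and by dominated convergence,
\begin{equation}\label{eq:tau}
\lim_{k\to\infty}\E\Gamma_{xy}=\tau(y-x)\qquad\text{and}\qquad\lim_{|x|\to\infty}\tau(x)=0 .
\end{equation}

\begin{proof}[Proof of item 1 of Theorem~\ref{thm:main}]
The first sentence is contained in Lemmas~\ref{lem:gibbs} and~\ref{lem:limit}. Given the other edges, each lattice edge is open with probability at most $\beta/(1+\beta)$. So $\theta(\beta)=0$ for small $\beta$, by comparison with bond percolation. Finally, let $\lambda_1,\dots,\lambda_{N^d-1}$ be the non-zero eigenvalues of the Laplacian of the torus. The effective resistance from any vertex to $\partial$ is
\[
\frac1{hN^d}+\frac1{N^d}\sum_i\frac1{h+\beta\lambda_i},
\]
which tends to $R_d/\beta$ along admissible sequences. The lower bound on $\theta$ follows from Theorem~\ref{thm:resistance} and Lemma~\ref{lem:theta}.
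\end{proof}

\section{Continuity}
In this section, we prove item 2 of Theorem~\ref{thm:main}. We apply Section~\ref{sec:rep} to $\arb^N_{\beta,h}$, so that the law of $(\psi,\Gamma)$ is invariant under the symmetries of the torus. We write $\bar\psi_x$ for the average of $\psi$ over $x+\Lambda_L$, and we set $B(x,r):=x+[-r,r]^d\cap\Z^d$ and $|x|_+:=\max(|x|,1)$. We begin by upgrading the positivity of $\theta$ to a bound on every moment of $\psi$.

\begin{lem}\label{lem:moments}
If $\theta(\beta)>0$, then $\limsup\E\psi_o^s<\infty$ for every $s\in\R$ along every admissible sequence.
\end{lem}

\begin{proof}
By item 3 of Lemma~\ref{lem:dictionary}, it is enough to treat $s=-n/2$ for each integer $n\geq1$. By passing to subsequences, we may assume that the arboreal gas converges. Write $\theta:=\theta(\beta)$. We have $\E\bar\psi_o\to\theta$, and by Lemma~\ref{lem:variance} and \eqref{eq:tau},
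\[
\limsup\Var\bar\psi_o\leq L^{-2d}\sum_{x,y\in\Lambda_L}\tau(y-x),
\]
which tends to $0$ as $L\to\infty$. So we can fix $L$ such that eventually $\nu(\bar\psi_o\leq2\theta)\geq\frac12$ and $\nu(\bar\psi_o\leq\theta/2)\leq\frac12 4^{-n-1}$. By Lemma~\ref{lem:tail}, $\limsup\E\bar\psi_o^{-n}<\infty$.

By the Cauchy--Schwarz inequality, it remains to bound the moments of $\bar\psi_o/\psi_o$ for this fixed $L$. The equation $H\psi=h$ gives $\psi_y/\psi_x\leq b_x/\beta$ for adjacent $x$ and $y$. Multiplying along paths, we see that it suffices to bound the moments of $b_x$. Let $W'$ be obtained from $W$ by multiplying all the weights at $x$ by $2^{-1/2}$. Substituting $b_x/2$ for $b_x$ in the integral \eqref{eq:partition} for $W'$ gives
\[
\E e^{b_x/4}=2^{3/2}e^{|W|-|W'|}\frac{Z(W')}{Z(W)}\leq3e^{2d\beta+h}.\qedhere
\]
\end{proof}

Conversely, moment bounds force $\Gamma$ to decay.

\begin{lem}\label{lem:flow}
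Let $p,M\geq1$ and $N\geq20$, and suppose that $\|\psi_o\|_{4p}\leq M$ and $\|1/\psi_o\|_{4p}\leq M$. There is $C=C(d)$ such that for every deterministic $v\geq0$ supported in $B(o,N/10)$, both $\|\ip v{gv}\|_p$ and $\|\ip v{\Gamma v}\|_p$ are at most
\[
CM^4\sum_{x,y}v_xv_y\Big(\frac1{\beta|x-y|_+^{d-2}}+\frac1{hN^{d-1}}\Big).
\]
\end{lem}

\begin{proof}
The unit current flow from $x$ to infinity in $\Z^d$ is the gradient of the lattice Green function, so it is $O(|z-x|_+^{1-d})$ on the edges at $z$. Restrict it to $B(x,N/4)$, and send the current that would leave this box directly to $\partial$. This defines a unit flow $j_x$ from $x$ to $\partial$. For $x,y\in B(o,N/10)$, summing over the lattice edges and over the edges at $\partial$ separately,
\[
\sum_e\frac{|j_x(e)||j_y(e)|}{W_e}\leq\frac C\beta\sum_{z\in\Z^d}|z-x|_+^{1-d}|z-y|_+^{1-d}+\frac{CN^{d-1}N^{2-2d}}h\leq\frac{C'}{\beta|x-y|_+^{d-2}}+\frac{C'}{hN^{d-1}} .
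\]
Applying \eqref{eq:thomson} to the flow $\sum_xv_x\psi_xj_x$ gives
\[
\ip v{\Gamma v}\leq\sum_{x,y}v_xv_y\sum_{e=zz'}\frac{|j_x(e)||j_y(e)|}{W_e}\cdot\frac{\psi_x\psi_y}{\psi_z\psi_{z'}}.
\]
The last factor has $L^p$ norm at most $M^4$, so the bound for $\Gamma$ follows from the triangle inequality. For $g$, use the flow $\sum_xv_xj_x$ instead.
\end{proof}

For the rest of this section, we take $h=\beta N^{-1/2}$. We abbreviate $m_N(\beta,h)$ to $m_N(\beta)$ and write $\E_\beta$ when we need to display the parameter. Given $M\geq1$, say that $\beta$ is \emph{$(N,M)$-good} if $\|1/\psi_o\|_8\leq M$. In this case $\E\psi_o^8=\E\psi_o^{-5}\leq M^8$, and $m_N(\beta)\geq1/M$ by Jensen's inequality.

We want to show that the law of $\psi_o$ changes slowly with $\beta$ as long as $\beta$ stays good. We first do this for the ratios
\[
Y_x:=\psi_x/\bar\psi_x\in(0,L^d].
\]
These are easier to control because they are unchanged when $\psi$ is multiplied by a constant.

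\begin{lem}\label{lem:lipschitz}
Let $F\in C^1([0,L^d])$. There is $C=C(d,L,F)$ such that if $N>2L$ and $\beta$ is $(N,M)$-good, then
\[
\Big|\frac d{d\beta}\E_\beta F(Y_o)\Big|\leq CM\beta^{-3/2}.
\]
\end{lem}

\begin{proof}
Write $W=\beta W_1$, $h=\beta h_1$ and $H=\beta H_1$, and use the diagonal of $H_1$ as the variable of integration. Then $\psi=H_1^{-1}h_1$ does not involve $\beta$, and the density is proportional to $\sqrt{\det H_1}\,e^{-\beta U}$, where $U:=\frac12\tr H_1+\frac12\ip{h_1}{H_1^{-1}h_1}$. Let $S:=\sum_xF(Y_x)$. By translation invariance,
\begin{equation}\label{eq:derivative}
\Big|\frac d{d\beta}\E_\beta F(Y_o)\Big|=N^{-d}\,|\Cov(S,U)|\leq N^{-d}\sqrt{\Var S\cdot\Var U}.
\end{equation}
By Lemma~\ref{lem:partition}, the normalising constant of this density is a constant multiple of $\beta^{-3N^d/2}e^{-\beta|W_1|}Z(\beta W_1)$, and $\log Z(\beta W_1)$ is concave in $\beta$. Since $\Var U$ is the second logarithmic derivative of the normalising constant, $\Var U\leq\frac32N^d\beta^{-2}$.

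By Lemma~\ref{lem:variance}, $\Var S\leq\E\ip v{gv}$, where $v_y:=\psi_y\,\partial S/\partial\psi_y$. The contribution of the term $F(Y_x)$ to $v_y$ is
\[
F'(Y_x)\,Y_x\Big(\mathbf 1_{y=x}-\mathbf 1_{y\in x+\Lambda_L}\frac{\psi_y}{L^d\bar\psi_x}\Big).
\]
As a function of $y$, this is bounded by a constant, is supported in $x+\Lambda_L$, and sums to zero. So it is the divergence of a bounded flow on the edges of $x+\Lambda_L$. Summing over $x$, we find that $v$ is the divergence of a flow that uses only lattice edges and is bounded by a constant depending on $d$, $L$ and $F$. Since $\E c_e^{-1}\leq M^2/\beta$ for every lattice edge, \eqref{eq:thomson} gives $\Var S\leq CN^dM^2/\beta$. Now apply \eqref{eq:derivative}.
\end{proof}

The identity $\E\psi_o^2=\E\psi_o$ lets us recover the scale of $\psi$ from these ratios.

\begin{lem}\label{lem:equicontinuity}
Fix $\beta_0>0$ and $M\geq1$. Let $N\to\infty$ along a sequence, and suppose that $\beta_N\to\beta_0$ and that every point of the closed interval between $\beta_0$ and $\beta_N$ is $(N,M)$-good. Then
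\begin{enumerate}[topsep=0pt]
\item $m_N(\beta_N)\to\theta(\beta_0)$;
\item $\E_{\beta_N}\phi(\psi_o)-\E_{\beta_0}\phi(\psi_o)\to0$ for every $\phi\in C^1([0,\infty))$ with bounded derivative.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta$ stand for either $\beta_0$ or $\beta_N$, and let $m:=m_N(\beta)=\E\bar\psi_o$. In this proof, $C$ depends only on $d$, $\beta_0$ and $M$. By Lemmas~\ref{lem:variance} and~\ref{lem:flow}, $\limsup_N\|\bar\psi_o-m\|_2^2\leq CL^{2-d}$. By goodness and convexity, $\|\bar\psi_o-m\|_8\leq2M$ and $\|Y_o\|_4\leq\|\psi_o\|_8\|1/\bar\psi_o\|_8\leq M^2$. Since $\psi_o-mY_o=Y_o(\bar\psi_o-m)$, H\"older's inequality gives
\begin{equation}\label{eq:approx}
\limsup_{N\to\infty}\|\psi_o-mY_o\|_2\leq\limsup_{N\to\infty}\|Y_o\|_4\,\|\bar\psi_o-m\|_2^{1/3}\,\|\bar\psi_o-m\|_8^{2/3}\leq CL^{(2-d)/6}=:\eps_L .
\end{equation}
Now $\|\psi_o\|_2=\sqrt m$ by Lemma~\ref{lem:dictionary}. Dividing \eqref{eq:approx} by $m\geq1/M$, we obtain
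\[
\limsup_{N\to\infty}\big|m^{-1/2}-\|Y_o\|_2\big|\leq M\eps_L .
\]
For fixed $L$, Lemma~\ref{lem:lipschitz} gives $\E_{\beta_N}Y_o^2-\E_{\beta_0}Y_o^2\to0$. Therefore $\limsup_N|m_N(\beta_N)^{-1/2}-m_N(\beta_0)^{-1/2}|\leq2M\eps_L$. Since $L$ is arbitrary and $m_N(\beta_0)\to\theta(\beta_0)$, this proves item 1.

By item 1 and \eqref{eq:approx}, for both choices of $\beta$,
\[
\limsup_{N\to\infty}\big|\E_\beta\phi(\psi_o)-\E_\beta\phi\big(\theta(\beta_0)Y_o\big)\big|\leq\eps_L\sup|\phi'| .
\]
Item 2 follows by applying Lemma~\ref{lem:lipschitz} to $F(y):=\phi(\theta(\beta_0)y)$ and then letting $L\to\infty$.
\end{proof}

\begin{proof}[Proof of item 2 of Theorem~\ref{thm:main}]
Since $\theta$ is non-negative and upper semicontinuous, it is continuous wherever it vanishes. So fix $\beta_0$ with $\theta(\beta_0)>0$. By Lemma~\ref{lem:moments} with $s=-10$ and Markov's inequality, we can choose $r\in(0,\frac12]$ such that at $\beta_0$ we have $\nu(\psi_o\leq2r)\leq r^9/4$ for all large $N$. Take a smooth function $\phi$ with $\mathbf 1_{[0,r]}\leq\phi\leq\mathbf 1_{[0,2r]}$ on $[0,\infty)$, and define $u_N(\beta):=\E_\beta\phi(\psi_o)$. Each $u_N$ is continuous, and $u_N(\beta_0)\leq r^9/4$ for large $N$. Setting $M:=2/r$, Lemma~\ref{lem:tail} with $k=8$ and $s=1$ shows that
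\begin{equation}\label{eq:good}
u_N(\beta)\leq r^9/2\qquad\Longrightarrow\qquad\beta\text{ is $(N,M)$-good}.
\end{equation}

We claim that there is $\delta>0$ such that $u_N<r^9/2$ on $[\beta_0-\delta,\beta_0+\delta]$ for all large $N$. Suppose not. Then along some sequence $N\to\infty$, a closest point $\beta_N$ to $\beta_0$ with $u_N(\beta_N)=r^9/2$ exists and converges to $\beta_0$. By \eqref{eq:good}, every point between $\beta_0$ and $\beta_N$ is $(N,M)$-good. So $u_N(\beta_N)-u_N(\beta_0)\to0$ by item 2 of Lemma~\ref{lem:equicontinuity}. This is a contradiction, because the difference is at least $r^9/4$.

Thus every point of $[\beta_0-\delta,\beta_0+\delta]$ is $(N,M)$-good for all large $N$. Given a sequence $\beta_i\to\beta_0$, use Lemma~\ref{lem:theta} to choose $N_1<N_2<\dots$ with $|m_{N_i}(\beta_i)-\theta(\beta_i)|\leq1/i$. By item 1 of Lemma~\ref{lem:equicontinuity}, $m_{N_i}(\beta_i)\to\theta(\beta_0)$. Hence $\theta(\beta_i)\to\theta(\beta_0)$, and $\theta$ is continuous.

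Finally, item 1 of the theorem shows that $0<\beta_c<\infty$. So $\theta(\beta_c)=0$ by continuity, and Lemma~\ref{lem:gibbs} gives the statement about Gibbs measures.
\end{proof}

\section{Supercritical phase}
In this section, we prove item 3 of Theorem~\ref{thm:main} and Corollary~\ref{cor:volume}. Fix $\beta$ with $\theta:=\theta(\beta)>0$, an infinite-volume arboreal gas $\arb_\beta$, and an admissible sequence that defines it.

By Lemmas~\ref{lem:moments} and~\ref{lem:flow}, all the moments of $\psi_x$, $1/\psi_x$ and $\Gamma_{xy}\leq\sqrt{\Gamma_{xx}\Gamma_{yy}}$ are eventually bounded along this sequence. After passing to a subsequence, $(\psi,\Gamma)$ converges in finite-dimensional distributions, with convergence of all moments. From now on, $\psi$, $\Gamma$, $g$ and $c_{xy}=\beta\psi_x\psi_y$ denote the limiting fields on $\Z^d$. Their law is invariant under the symmetries of $\Z^d$, and
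\begin{equation}\label{eq:limit-dictionary}
\E\psi_o=\theta\qquad\text{and}\qquad\tau(x)=\E\Gamma_{ox}=\E\big[\psi_o\psi_x\,g(o,x)\big].
\end{equation}
Lemma~\ref{lem:variance} remains valid for functions of finitely many coordinates with bounded continuous gradient. Lemma~\ref{lem:flow} remains valid for every $p$ and every finitely supported $v\geq0$, without the term involving $h$. Since $h\to0$, we also have $\sum_{z\sim x}c_{xz}\big(g(x,y)-g(z,y)\big)=\mathbf 1_{x=y}$. Below, \emph{harmonic} always refers to the conductances $c$.

\begin{lem}\label{lem:environment}
\hfill
\begin{enumerate}[topsep=0pt]
\item The field $\psi$ is ergodic under translations.
\item We have $\E[\psi_o\psi_x]\to\theta^2$ as $|x|\to\infty$.
\item Almost surely, $g$ is the minimal Green function of the network $(\Z^d,c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be a smooth compactly supported function of finitely many coordinates of $\psi$. By Lemma~\ref{lem:variance}, and since $\Gamma_{xy}\geq0$ and $\tau(x)\to0$, the variance of the average of the translates of $F$ over $\Lambda_L$ tends to $0$ as $L\to\infty$. Such functions are dense in $L^2$, so item 1 follows.

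For item 2, let $\tau_n(x):=\arb_\beta(x\in K_o,\ |K_o|=n)$. This function is finitely supported. It is also positive definite, because $\sum_{x,y}a_xa_y\tau_n(y-x)$ is the expected sum of $(\sum_{x\in K}a_x)^2$ over the trees $K$ with $n$ vertices. So the spectral measure of $\tau=\sum_n\tau_n$ is absolutely continuous. Applying Lemma~\ref{lem:variance} to linear functions shows that $\tau(x)-\Cov(\psi_o,\psi_x)$ is positive definite. Hence the spectral measure of $x\mapsto\Cov(\psi_o,\psi_x)$ is dominated by that of $\tau$, and the Riemann--Lebesgue lemma gives $\Cov(\psi_o,\psi_x)\to0$.

For item 3, let $g_B$ be the Green function of $c$ with zero boundary values outside a finite box $B$. In finite volume, $g-g_B$ is positive semidefinite and has non-negative entries, and these properties pass to the limit. As $B\uparrow\Z^d$, $g_B$ increases to the minimal Green function $g_\infty$. So $q:=g-g_\infty$ is positive semidefinite, is harmonic in each variable, and satisfies $0\leq q\leq g$. By harmonicity,
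\[
\sum_{y\sim o}c_{oy}\big(q(o,o)-2q(o,y)+q(y,y)\big)=\sum_{y\sim o}c_{oy}\big(q(y,y)-q(o,o)\big).
\]
The right-hand side is integrable and has mean zero by translation invariance. Each term on the left is non-negative, so each vanishes almost surely. By the Cauchy--Schwarz inequality for $q$, it follows that $q(o,\cdot)=q(y,\cdot)$ for all $y\sim o$. The same holds at every vertex, so $q$ is equal to a random constant $s\geq0$. Finally, by \eqref{eq:limit-dictionary},
\[
\big(\E\sqrt s\big)^2\leq\E[s\psi_o\psi_x]\;\E\big[(\psi_o\psi_x)^{-1}\big]\leq\tau(x)\,\E\psi_o^{-2}.
\]
Letting $|x|\to\infty$ gives $s=0$.
\end{proof}

We have shown that $c$ is a stationary ergodic conductance field with all positive and negative moments. We now quote two results about such fields in dimensions $d\geq3$.

The first is the local boundedness theorem of Bella and Sch\"affner \cite[Theorem 2]{BS}, which we apply with both of its exponents equal to $d$. There are constants $C$ and $a$, depending only on $d$, such that if $n\geq1$ and $u$ is harmonic at every point of $B(x,2n)$, then
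\begin{equation}\label{eq:BS}
|u(x)|\leq\Xi(x,n)\avg_{y\in B(x,2n)}|u(y)|,\qquad\text{where}\quad\Xi(x,n):=C\Big(\avg_{e\subseteq B(x,2n)}c_e^{\,d}\cdot\avg_{e\subseteq B(x,2n)}c_e^{-d}\Big)^a .
\end{equation}
The theorem is stated there for functions that are harmonic on all of $\Z^d$. This is no restriction: each vertex outside a cube has at most one neighbour in it, so a function that is harmonic on a cube can be extended harmonically one layer at a time. By Jensen's and H\"older's inequalities, each moment of $\Xi(x,n)$ is bounded uniformly in $x$ and $n$.

The second is the local limit theorem of Andres, Deuschel and Slowik \cite[Theorem 1.14]{ADS}. It applies to stationary ergodic conductances with $\E c_e^p<\infty$ and $\E c_e^{-p'}<\infty$ for some $p,p'>1$ satisfying $1/p+1/p'<2/d$. It states that for each $z\in\R^d\backslash\{0\}$, almost surely, $n^{d-2}g(o,\lfloor nz\rfloor)$ converges to a fixed positive multiple of the Green function at $z$ of a Brownian motion with deterministic non-degenerate covariance. In our case, lattice symmetry forces this covariance to be scalar. So there is a constant $\kappa\in(0,\infty)$ such that for each $z\neq0$,
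\begin{equation}\label{eq:ADS}
n^{d-2}g(o,\lfloor nz\rfloor)\to\kappa|z|^{2-d}\qquad\text{almost surely.}
\end{equation}

\begin{lem}\label{lem:green}
\hfill
\begin{enumerate}[topsep=0pt]
\item For every $p\geq1$, there is $C_p<\infty$ such that $\|g(o,x)\|_p\leq C_p|x|_+^{2-d}$ for all $x\in\Z^d$.
\item We have $|x|^{d-2}g(o,x)\to\kappa$ in $L^2$ as $|x|\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For item 1, we may assume that $n:=\lfloor\max_i|x_i|/10\rfloor\geq1$. The boxes $B(o,2n)$ and $B(x,2n)$ are disjoint. Let $v$ be the sum of the uniform probability measures on these two boxes. Applying \eqref{eq:BS} in each variable and using that $g$ has non-negative entries,
\[
g(o,x)\leq\Xi(o,n)\,\Xi(x,n)\avg_{y\in B(o,2n)}\ \avg_{z\in B(x,2n)}g(y,z)\leq\Xi(o,n)\,\Xi(x,n)\ip v{gv}.
\]
By Lemma~\ref{lem:flow}, $\|\ip v{gv}\|_{3p}=O(n^{2-d})$. Item 1 follows from H\"older's inequality.

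For item 2, let $n:=\lfloor|x|\rfloor$. By compactness, it suffices to consider a sequence along which $x/n$ converges to a unit vector $\xi$. The function $u(y):=n^{d-2}g(o,y)-\kappa$ is harmonic away from $o$. Fix a small $\eps>0$ and apply \eqref{eq:BS} on $B(x,2\lfloor\eps n\rfloor)$. For large $n$, this gives
\[
\|u(x)\|_2\leq C\avg_{y\in B(x,2\lfloor\eps n\rfloor)}\|u(y)\|_4\leq C'\eps^{-d}\int_{\xi+[-3\eps,3\eps]^d}\big\|u(\lfloor nz\rfloor)\big\|_4\,dz,
\]
with constants that do not depend on $\eps$. By item 1 and \eqref{eq:ADS}, the integrand is uniformly bounded and converges pointwise to $\kappa\big||z|^{2-d}-1\big|$, which is $O(\eps)$. So $\limsup\|u(x)\|_2=O(\eps)$, and $\eps$ was arbitrary.
\end{proof}

\begin{proof}[Proof of item 3 of Theorem~\ref{thm:main}]
By \eqref{eq:limit-dictionary},
\[
\big||x|^{d-2}\tau(x)-\kappa\,\E[\psi_o\psi_x]\big|\leq\|\psi_o\|_4^2\,\big\||x|^{d-2}g(o,x)-\kappa\big\|_2 .
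\]
So Lemmas~\ref{lem:environment} and~\ref{lem:green} give $|x|^{d-2}\tau(x)\to\alpha:=\kappa\theta^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
We write $\arb_\beta[\,\cdot\,]$ for expectation under $\arb_\beta$. For an integer $r\geq1$, let $X:=|K_o\cap B(o,r)|\,\mathbf 1_{|K_o|<\infty}$. Then
\[
\sum_{k=1}^n\arb_\beta\big(k\leq|K_o|<\infty\big)\geq\arb_\beta[\min(X,n)],
\]
and item 3 of Theorem~\ref{thm:main} gives $\arb_\beta[X]\geq cr^2$ for some $c>0$. The left-hand side above is always positive, so we may assume that $n$ is large. When $d=3$, take the largest $r$ with $(2r+1)^3\leq n$. Then $\min(X,n)=X$, which has expectation at least a constant multiple of $n^{2/3}$, as required.

Now let $d\geq4$. We bound the second moment of $X$ by a tree-graph argument. If $x,y\in K_o$, then $K_o$ contains a tree $A$ made of three paths $\gamma_1,\gamma_2,\gamma_3$, possibly of length zero, that run from a vertex $z$ to $o$, $x$ and $y$ and meet only at $z$. By Lemmas~\ref{lem:dictionary} and~\ref{lem:limit},
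\[
\arb_\beta(A\subseteq K_o,\ |K_o|<\infty)=W_A\,\E\det\Gamma_A\leq\E\Big[\Gamma_{zz}^{-2}\prod_{i=1}^3W_{\gamma_i}\det\Gamma_{\gamma_i}\Big].
\]
Here we applied Fischer's inequality, which bounds the determinant of a positive semidefinite matrix by the product of the determinants of its diagonal blocks, to the Schur complement of $\Gamma_{zz}$ in $\Gamma_A$. Passing to the limit in finite partial sums of \eqref{eq:paths} gives $\sum_\gamma W_\gamma\det\Gamma_\gamma\leq\Gamma_{zx}$, where $\gamma$ ranges over the self-avoiding paths from $z$ to $x$. Also, $1/\Gamma_{zz}$ has all moments because $g(z,z)\geq1/\sum_{z'\sim z}c_{zz'}$. So by H\"older's inequality and Lemma~\ref{lem:green},
\[
\arb_\beta(x,y\in K_o,\ |K_o|<\infty)\leq\sum_z\E\big[\Gamma_{zz}^{-2}\,\Gamma_{zo}\Gamma_{zx}\Gamma_{zy}\big]\leq C\sum_z|z|_+^{2-d}|z-x|_+^{2-d}|z-y|_+^{2-d}.
\]
Summing over $x,y\in B(o,r)$ and using that $3(d-2)>d$,
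\[
\arb_\beta[X^2]\leq C\sum_z|z|_+^{2-d}\min\big(r^2,\ r^d|z|_+^{2-d}\big)^2\leq C'r^6 .
\]
Since $\min(X,n)\geq X-X^2/n$, we obtain $\arb_\beta[\min(X,n)]\geq cr^2-C'r^6/n$. Taking $r=\lfloor\eps n^{1/4}\rfloor$ for a sufficiently small $\eps>0$ makes this at least a constant multiple of $n^{1/2}$.
\end{proof}

\end{document}
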